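\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ideal}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ack}{\operatorname{Ack}}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Hypergraph removal in logarithmically many steps]{The hypergraph removal lemma in logarithmically many steps, and a tower bound for three-dimensional corners}
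\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the removal lemma for a $k$-uniform hypergraph with $m$ edges holds with $1/\delta=\Ack_k(m\ln(1/\eps)+O(1))$. This extends Fox's bound for graphs to every uniformity, as predicted by Moshkovitz and Shapira; for $k\ge3$ the earlier bounds were no better than $\Ack_k(\eps^{-O(1)})$. The same bound holds in the abstract setting of Tao's infinitary removal lemma. A localised form of the argument shows that a subset of $[n]^3$ of density $\alpha$ contains a three-dimensional corner once $n$ exceeds a tower of height $O(\log(1/\alpha))$.
\end{abstract}

\maketitle

\section{Introduction}

Many arguments in combinatorics examine an object at finer and finer scales until nothing new appears. For a qualitative conclusion it does not matter how long this takes, and one may as well pass to a limit. For a quantitative conclusion, the number of scales is usually the dominant cost. A basic example is the \emph{hypergraph removal lemma} of Gowers \cite{gowers-hyper} and Nagle, R\"odl, Schacht and Skokan \cite{nrs}, \cite{rs}, which extends the triangle removal lemma of Ruzsa and Szemer\'edi \cite{rsz}. Tao \cite{tao} derived it from an infinitary statement about relatively independent $\sigma$-algebras, which comes with no bound. The finitary proofs, including the one in \cite{tao-hyper}, use at least polynomially many scales.

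To describe the resulting bounds, put $\Ack_1(x):=2^x$, and let $\Ack_{j+1}(x)$ be the result of applying $\Ack_j$ to the number $1$ a total of $x$ times. Thus $\Ack_2$ is the tower function. For graphs, Fox \cite{fox} proved the removal lemma with $1/\delta=\Ack_2(O(\log(1/\eps)))$; see \cite{ms-sparse} for a second proof. For $k$-uniform hypergraphs, Moshkovitz and Shapira \cite[\S1.1]{ms} record that the best known bounds are at least $\Ack_k(\operatorname{poly}(1/\eps))$, and predict that the polynomial can be replaced by a logarithm. Our main result confirms this prediction.

\begin{theorem}[Hypergraph removal lemma, logarithmic bound]\label{main}
Let $k\ge2$, and let $H$ be a $k$-uniform hypergraph with $v$ vertices and $m\ge1$ edges. There is an integer $C=C(H)$ with the following property. Let $0<\eps\le1/2$ and
$$1/\delta:=\Ack_k\big(\lceil m\ln(1/\eps)\rceil+C\big).$$
Then any $k$-uniform hypergraph on $n$ vertices with at most $\delta n^v$ copies of $H$ can be made $H$-free by deleting at most $\eps n^k$ edges. If any two edges of $H$ share at most $t$ vertices, where $1\le t<k$, then $\Ack_k$ may be replaced by $\Ack_{t+1}$.
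\end{theorem}

For graphs this recovers Fox's theorem with a smaller coefficient; for triangles the tower has height $3\ln(1/\eps)+O(1)$. The proof also bounds the complexity of the sets doing the removal (Theorem \ref{product}). In Section \ref{abstract-sec} we strengthen the main theorem of \cite{tao} in its own abstract setting: the intersection assumed there to be null need only have probability at most a $\delta$ of the above shape.

By the usual reduction \cite{soly}, Theorem \ref{main} gives a bound of type $\Ack_3$ for four-point patterns in the multidimensional Szemer\'edi theorem. In this case the arithmetic structure lets us save a whole level of the hierarchy. Write $[n]:=\{1,\dots,n\}$.

\begin{theorem}[Three-dimensional corners]\label{corners}
There is an absolute constant $C$ such that if $0<\alpha\le1/2$ and $n\ge\Ack_2(\lceil C\ln(1/\alpha)\rceil)$, then every $A\subseteq[n]^3$ with $|A|\ge\alpha n^3$ contains points
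$$x,\quad x+(r,0,0),\quad x+(0,r,0),\quad x+(0,0,r)\qquad\text{with } r\ne0.$$
\end{theorem}

The same type of bound follows for every four-point pattern, for instance axis-parallel squares in $[n]^2$ (Remark \ref{patterns}). Far better bounds are known for planar corners \cite{shkredov}, \cite{jllos}, but we know of no earlier tower bound for squares or three-dimensional corners; see \cite[\S4.2]{peluse} for these problems. Shelah \cite{shelah} has recently announced a bound for the density Hales--Jewett theorem in the Grzegorczyk class $\mathcal{E}^5$, the class of $\Ack_3$. That bound applies to patterns of every size.

The new ingredient in Theorem \ref{main} is the way in which the scale is selected, which we explain in Section \ref{motivation}. The regularisation in Section \ref{reg-sec} follows known lines. It combines the weak regularity lemma of Frieze and Kannan \cite{fk} with the coarse and fine factors of \cite{tao-hyper}, and a conclusion of essentially the same form appears in recent work of Lim \cite{lim}. We prove it in full because we need its position in the Ackermann hierarchy.

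We do not prove that Theorem \ref{main} is optimal, and we leave open whether a fixed level of the hierarchy suffices for all $k$. The bound does have the same shape as the lower bound $\Ack_k(\log(1/p))$ in \cite{ms} for regular partitions of $k$-uniform hypergraphs of density $p$.

\section{Motivation: limits of chains}\label{motivation}

The lemma on limits of chains in \cite[\S5]{tao} selects one factor from an increasing chain, so fine that each of the given events is nearly measurable. It then discards the region where the conditional probability of an event is not close to $1$, and applies the union bound. The energy increment method needs polynomially many scales to find a single scale at which only $\eps$ is discarded.

However, different points may use different scales. The following variant of the martingale proof of the conditional Borel--Cantelli lemma shows that, outside a set of measure $\eps$, a point of the event sees a conditional probability bounded away from $1$ only $O(\log(1/\eps))$ times. Given $m$ events and $O(m\log(1/\eps))$ scales, each remaining point of their intersection therefore has a scale which suits all $m$ events at once.

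\begin{lemma}[Finite chains]\label{chain}
Let $\cG_0\subseteq\dots\subseteq\cG_{T-1}$ be factors (that is, $\sigma$-algebras) of a finite probability space without null points. Let $D_0,\dots,D_{T-1}$ be events with $D_i\in\cG_{i+1}$ for $i<T-1$, and put $p_i:=\P(D_i|\cG_i)$. Then for every $\lambda>0$,
$$\P\Big(\bigwedge_{i<T}D_i\wedge\Big\{\prod_{i<T}p_i<\lambda\Big\}\Big)\le\lambda.$$
\end{lemma}

\begin{proof}
Let $W_i$ equal $1/p_i$ on $D_i$ and $0$ elsewhere. Then $\E(W_i|\cG_i)\le1$, and $W_0,\dots,W_{i-1}$ are $\cG_i$-measurable. Hence $\E(W_0\cdots W_{T-1})\le1$, and Markov's inequality gives the claim.
\end{proof}

\section{A regularity lemma for product spaces}\label{reg-sec}

Let $V$ be a finite set, and let $(\Omega,\P)$ be a product, indexed by $V$, of finite probability spaces without null points. For $s\subseteq V$ let $\B_s$ be the factor generated by the coordinates in $s$. We write $\I(E)$ for the indicator of an event $E$.

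Fix a family $\cL$ of subsets of $V$ which contains $\emptyset$ and is closed under intersection, and put $L:=|\cL|$. The \emph{height} $h(s)$ of $s\in\cL$ is the largest $j$ for which $\cL$ contains a chain $\emptyset=s_0\subsetneq\dots\subsetneq s_j=s$. If $s'\ne s$ and $h(s')\le h(s)$, then $s'$ does not contain $s$.

\begin{definition}[Systems and good points]
A \emph{$j$-system} $\cQ$ consists of a factor $\cQ_s\subseteq\B_s$ for each $s\in\cL$ with $1\le h(s)\le j$. Its \emph{size} is the product of the numbers of atoms of these factors. A \emph{refinement} of $\cQ$ is obtained by enlarging them. For $e\subseteq V$ we put $\cQ[e]:=\bigvee_{s\subseteq e}\cQ_s$, and let $\cQ[e](x)$ be the atom of this factor containing $x$.

A point $x\in\Omega$ is \emph{$(\eta,N)$-good} for $\cQ$ if $\P(\cQ[V](x))\ge1/N$ and
$$\big|\E\big(\phi\,\big|\,\cQ[V](x)\big)-\E\big(\phi\,\big|\,\cQ[e](x)\big)\big|\le\eta$$
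for every $e\in\cL$ and every $\B_e$-measurable $\phi:\Omega\to[0,1]$.
\end{definition}

Goodness is our substitute for relative independence.

\begin{lemma}[Weak regularity]\label{weak}
Let $j\ge2$ and $\gamma>0$, let $\cQ$ be a $(j-1)$-system, and let $C_i\in\B_{s_i}$ with $h(s_i)=j$ for $1\le i\le q$. Then $\cQ$ has a refinement $\cQ'$, larger in size by a factor of at most $2^{Lq/\gamma^2}$, such that
$$\big|\E\big((\I(C_i)-\P(C_i|\cQ'[s_i]))\,\Phi\big)\big|\le\gamma$$
for every $i$ and every product $\Phi$ of $[0,1]$-valued functions, each measurable in some $\B_e$ with $e\in\cL$ and $e\not\supseteq s_i$.
\end{lemma}

\begin{proof}
Start with $\cQ'=\cQ$, and suppose the inequality fails for some $i$ and $\Phi$. It still fails after the coordinates outside $s_i$ are frozen at suitable values. Each term of $\Phi$ is then measurable in some $\B_t$, where $t=e\cap s_i\in\cL$ is a proper subset of $s_i$. Group the terms by $t$, and write each $[0,1]$-valued function as an average of indicators. We find that the inequality fails for some $\Phi=\prod_t\I(G_t)$, where $G_t\in\B_t$ and $\emptyset\ne t\subsetneq s_i$.

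Adjoin $G_t$ to $\cQ'_t$ for each $t$. This multiplies the size by at most $2^L$. By Cauchy--Schwarz and Pythagoras' theorem, it increases $\sum_i\|\P(C_i|\cQ'[s_i])\|_{L^2}^2$ by more than $\gamma^2$. This sum lies in $[0,q]$, so there are at most $q/\gamma^2$ steps.
\end{proof}

\begin{lemma}[Adding a level]\label{count}
Let $j\ge2$, let $\cQ$ be a $(j-1)$-system, and let $\cP_s\subseteq\B_s$ be a factor for each $s$ of height $j$. Let $a,\eta,\theta\in(0,1]$ satisfy $16L\theta\le\eta a^L$, and let $N\ge1$. Let $\cQ'$ be given by Lemma \ref{weak} for the atoms of all the $\cP_s$, with $\gamma=\theta/N$. For an atom $C$ of $\cP_s$ put
$$b_C:=\P(C|\cQ'[s])-\P(C|\cQ[s]).$$
Suppose that $x$ is $(\theta,N)$-good for $\cQ$, and that for each $s$ of height $j$ the atom $C_s$ of $\cP_s$ containing $x$ obeys
\begin{equation}\label{typical}
a_s:=\P\big(C_s\,\big|\,\cQ[s](x)\big)\ge a,\qquad \E\big(|b_{C_s}|\,\big|\,\cQ[s](x)\big)\le\theta.
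\end{equation}
Then $x$ is $(\eta,2N/a^L)$-good for the $j$-system formed by $\cQ$ and the $\cP_s$.
\end{lemma}

\begin{proof}
Throughout, $s$ ranges over the sets of height $j$. Put $B:=\cQ[V](x)$. On $B$ we have
$$\I(C_s)=a_s+b_{C_s}+\big(\I(C_s)-\P(C_s|\cQ'[s])\big).$$
Goodness and \eqref{typical} give $\E(|b_{C_s}|\,|B)\le2\theta$. If $\Phi$ is a product of the kind allowed for $s$ in Lemma \ref{weak}, then so is $\Phi\I(B)$. Since $\gamma/\P(B)\le\theta$, we conclude that
\begin{equation}\label{replace}
\big|\E(\I(C_s)\Phi|B)-a_s\E(\Phi|B)\big|\le3\theta.
\end{equation}
Let $A:=B\wedge\bigwedge_sC_s$ be the atom of $x$ in the new system. Applying \eqref{replace} to each $s$ in turn gives $\P(A|B)\ge a^L-3L\theta\ge a^L/2$. In particular $\P(A)\ge a^L/2N$.

Now let $e\in\cL$, and let $\phi:\Omega\to[0,1]$ be $\B_e$-measurable. Put $B_e:=\cQ[e](x)$, $A_e:=B_e\wedge\bigwedge_{s\subseteq e}C_s$ and $a':=\prod_{s\not\subseteq e}a_s$. Use \eqref{replace} for each $s\not\subseteq e$, and then apply goodness to the $\B_e$-measurable function which remains. This yields
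$$\big|\E(\phi\I(A)|B)-a'\,\E(\phi\I(A_e)|B_e)\big|\le4L\theta.$$
The same estimate holds with $\phi=1$. Taking the quotient, we obtain
$$|\E(\phi|A)-\E(\phi|A_e)|\le 8L\theta/\P(A|B)\le\eta.\qedhere$$
\end{proof}

\begin{proposition}[Regularity lemma]\label{reg}
There are integers $c_j\ge2$, depending only on $j$ and $L$, with the following property. Put $R_1(M):=M^{2L}$ and $R_j(M):=\Ack_j(M^{c_j})$ for $j\ge2$. Let $M\ge2$ be an integer and let $\cP$ be a $j$-system of size at most $M$. Then there are a refinement $\cQ$ of size at most $R_j(M)$, and events $Z_s\in\cQ[s]$ with $\P(Z_s)\le1/M$ for $1\le h(s)\le j$, such that every point outside all the $Z_s$ is $(1/M,R_j(M))$-good for $\cQ$.
\end{proposition}

\begin{proof}
First let $j=1$. The sets of height $1$ are pairwise disjoint, and each is either contained in or disjoint from any given $e\in\cL$. By independence, the two conditional expectations in the definition of goodness are equal. We may therefore take $\cQ=\cP$, and let $Z_s$ be the union of the atoms of $\cP_s$ of probability less than $M^{-2}$.

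Now let $j\ge2$ and assume the claim for $j-1$. Put $a:=1/(2M^2)$ and $\theta:=a^L/(16LM)$. The factors $\cP_s$ with $h(s)=j$ have $q\le LM$ atoms in total. Define
$$M_0:=1/\theta,\qquad N_i:=R_{j-1}(M_i),\qquad M_{i+1}:=2^{N_i^6}.$$
We construct successive refinements $\cQ_0,\cQ_0',\cQ_1,\cQ_1',\dots$ of the part of $\cP$ below height $j$. We obtain $\cQ_i$ from the preceding system by the induction hypothesis with parameter $M_i$. We obtain $\cQ_i'$ from $\cQ_i$ by Lemma \ref{weak}, applied to the $q$ atoms with $\gamma=\theta/N_i$. The size of $\cQ_i'$ is at most $N_i2^{LqN_i^2/\theta^2}\le M_{i+1}$, so the construction can continue.

By Pythagoras' theorem there is an $i\le q/\theta^4$ for which the functions $b_C$ associated with $\cQ_i,\cQ_i'$ satisfy $\sum_C\|b_C\|_{L^2}^2\le\theta^4$. Let $\cQ$ consist of $\cQ_i$ and the top factors of $\cP$. Below height $j$ we keep the exceptional events of $\cQ_i$. For $h(s)=j$, let $Z_s$ be the set of $x$ at which \eqref{typical} fails for this $s$, with $\cQ_i$ as the lower system. Each atom of $\cP_s$ contributes probability at most $a$ through the first condition and, by Markov's inequality, at most $\theta$ through the second. Hence $\P(Z_s)\le M(a+\theta)\le1/M$.

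By Lemma \ref{count}, every non-exceptional point is $(1/M,2N_i/a^L)$-good. Both $2N_i/a^L$ and the size of $\cQ$ are at most $N_i^2\le M_{i+1}$. Since $i$ and $M_0$ are $M^{O_L(1)}$, Lemma \ref{ack} bounds $M_{i+1}$ by $\Ack_j(M^{c_j})$ for a suitable $c_j$.
\end{proof}

\section{Proof of the hypergraph removal lemma}

We keep the notation of the previous section.

\begin{theorem}[Removal in product spaces]\label{product}
Suppose that the largest height in $\cL$ is $d\ge2$, and that it is attained by $m$ sets. Let $0<\eps\le1/2$ and $N:=\Ack_d(\lceil m\ln(1/\eps)\rceil+C)$, where $C$ is sufficiently large in terms of $L$. Let $E_e\in\B_e$, for non-empty $e\in\cL$, be events with $\P(\bigwedge_eE_e)\le1/N$. Then there are a $(d-1)$-system $\cQ$ of size at most $N$ and events $F_e\in\cQ[e]$ such that
$$\P(E_e\setminus F_e)\le\eps\ \text{ for all } e,\qquad \bigwedge_eF_e=\emptyset.$$
\end{theorem}

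\begin{proof}
In this proof $e$ ranges over the sets of height $d$, and $s$ over the other non-empty members of $\cL$. Put
$$T:=\lceil(m-\tfrac12)\ln(2/\eps)\rceil,\qquad \tau:=\frac{\eps}{2T},\qquad 2\kappa:=1-m\Big(1-\exp\Big(-\frac1{m-1/2}\Big)\Big).$$
We have $\kappa>0$. This is clear for $m=1$, and for $m\ge2$ it follows from $\int_{m-1}^m dt/t>1/(m-\frac12)$. Define
$$M_0:=\Big\lceil\max\Big(2^L,\frac T\eps,\frac{4m}{\kappa\tau^m}\Big)\Big\rceil,\qquad N_i:=R_{d-1}(M_i),\qquad M_{i+1}:=2^{N_i^6}.$$
Since $M_0=(2/\eps)^{O_L(1)}$, we have $T+\log^*M_0\le m\ln(1/\eps)+O_L(1)$. Lemma \ref{ack} therefore gives $M_T\le N$ if $C$ is large.

\emph{Step 1: the chain.} Start from the $(d-1)$-system generated by the $E_s$, and construct successive refinements $\cQ_0,\cQ_0',\dots,\cQ_{T-1},\cQ'_{T-1}$. Here $\cQ_i$ comes from Proposition \ref{reg} with parameter $M_i$, and has exceptional events $Z_{i,s}$. The system $\cQ_i'$ comes from Lemma \ref{weak}, applied to the $m$ events $E_e$ with $\gamma=N_i^{-2}$. Its size is at most $N_i2^{LmN_i^4}\le M_{i+1}$. We take $\cQ:=\cQ'_{T-1}$.

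Put $E_*:=\bigwedge_sE_s$ and
$$D_{i,e}:=\{\P(E_e|\cQ_i'[e])>\tau\}.$$
Then $\P(E_e\setminus D_{i,e})\le\tau$. Bound $\I(D_{i,e})$ by $\tau^{-1}\P(E_e|\cQ_i'[e])$, and use Lemma \ref{weak} to replace these conditional probabilities by $\I(E_e)$, one at a time. As $1/N\le N_i^{-2}$, we get
\begin{equation}\label{few}
\P\Big(E_*\wedge\bigwedge_eD_{i,e}\Big)\le\tau^{-m}(m+1)N_i^{-2}<\frac{\kappa}{N_i}\qquad(0\le i<T).
\end{equation}

\emph{Step 2: the removal.} Put $p_{i,e}:=\P(D_{i,e}|\cQ_i[e])$, and define
$$F_e:=\bigwedge_{i<T}D_{i,e}\wedge\Big\{\prod_{i<T}p_{i,e}\ge\frac\eps2\Big\},\qquad F_s:=E_s\setminus\bigcup_{i<T}Z_{i,s}.$$
These events lie in $\cQ[e]$ and $\cQ[s]$ respectively. Lemma \ref{chain}, applied to the factors $\cQ_i[e]$, gives $\P(E_e\setminus F_e)\le T\tau+\eps/2=\eps$. Also $\P(E_s\setminus F_s)\le T/M_0\le\eps$.

\emph{Step 3: choosing the scale.} Suppose that a point $x$ lies in every $F_e$ and every $F_s$. Then $\prod_{i,e}p_{i,e}(x)\ge(\eps/2)^m$, so some $i<T$ has $\prod_ep_{i,e}(x)\ge(\eps/2)^{m/T}$. By the inequality of arithmetic and geometric means,
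$$\sum_e(1-p_{i,e}(x))\le m\big(1-(\eps/2)^{1/T}\big)\le1-2\kappa.$$
The point $x$ is $(1/M_i,N_i)$-good for $\cQ_i$, and its atom $A:=\cQ_i[V](x)$ is contained in $E_*$. The union bound now gives
$$\P\Big(\bigwedge_eD_{i,e}\,\Big|\,A\Big)\ge1-\sum_e\Big(1-p_{i,e}(x)+\frac1{M_i}\Big)\ge\kappa.$$
Since $\P(A)\ge1/N_i$, this contradicts \eqref{few}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to prove the last assertion, since $t=k-1$ is always allowed. Let $G$ be the given hypergraph, let $V$ be the vertex set of $H$, and give $\Omega:=V(G)^V$ the uniform measure. Let $\cL$ consist of the edges of $H$ and their subsets of size at most $t$. This family is closed under intersection, and its members of largest height $t+1$ are the $m$ edges. For an edge $e$, let $E_e$ be the event that $e$ is mapped onto an edge of $G$. Put $E_s:=\Omega$ for the other non-empty $s\in\cL$.

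We may assume that $G$ contains a copy of $H$, so that $n\ge\delta^{-1/v}$. Allowing for non-injective maps, we have $\P(\bigwedge_eE_e)\le v!\,\delta+v^2\delta^{1/v}$. If $C(H)$ is large, Theorem \ref{product} thus applies with $\eps/(m2^k)$ in place of $\eps$.

For each edge $e$ of $H$, delete the images of $e$ under all maps in $E_e\setminus\bigwedge_{s\subseteq e}F_s$, where $s$ runs over the non-empty members of $\cL$ contained in $e$, including $e$. This deletes at most $\eps n^k$ edges in total. A surviving copy of $H$ would give a point lying in all the $F_s$, which is impossible.
\end{proof}

\section{A quantitative form of the infinitary removal lemma}\label{abstract-sec}

Now let $(\Omega,\B_{\max},\P)$ be any probability space, and let $\B_{\rm reg}\subseteq\B_{\max}$ be an algebra. Let $\ideal$ be a family of subsets of a finite set which is closed under taking subsets. As in \cite{tao}, we consider factors $(\B_e)_{e\in\ideal}$ with three properties:
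\begin{itemize}
\item countably many members of $\B_{\rm reg}$ generate $\B_e$;
\item $\B_e\subseteq\B_{e'}$ for $e\subseteq e'$;
\item for all $e,e_1,\dots,e_l\in\ideal$, the factor $\B_e$ is conditionally independent of $\bigvee_i\B_{e_i}$ given $\bigvee_i\B_{e\cap e_i}$.
\end{itemize}

\begin{theorem}[Infinitary removal lemma, quantitative version]\label{infinitary}
Suppose that the largest members of $\ideal$ have $d\ge2$ elements, and that there are $m$ of them. Let $0<\eps\le1/2$ and $1/\delta:=\Ack_d(\lceil m\ln(1/\eps)\rceil+C)$, where $C$ is sufficiently large in terms of $|\ideal|$. If $E_e\in\B_e$ and $\P(\bigwedge_{e\in\ideal}E_e)\le\delta$, then there are $F_e\in\B_e\cap\B_{\rm reg}$ with $\P(E_e\setminus F_e)\le\eps$ and $\bigwedge_{e\in\ideal}F_e=\emptyset$.
\end{theorem}

The same statement with $\delta=0$ is \cite[Theorem 4.2]{tao}. We use that theorem in the last step, to pass from a null intersection to an empty intersection of regular events.

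\begin{proof}
Put $L:=|\ideal|$ and $\eps':=\eps/4L$. Choose a $\{0,1\}^{\mathbf N}$-valued random variable $\xi_e$ generating $\B_e$, and list $\ideal$ in order of increasing size. By conditional independence, the law of $\xi_e$ given the earlier variables depends only on $(\xi_t)_{t\subsetneq e}$. Every probability kernel into a standard Borel space can be realised by a measurable function of an independent uniform variable. Hence there are independent uniform variables $u_e\in[0,1]$ and Borel maps $g_e$ such that the variables
$$\xi'_e:=g_e\big((\xi'_t)_{t\subsetneq e},u_e\big)$$
have the same joint law as the $\xi_e$.

Write $u_{\le e}:=(u_t)_{t\subseteq e}$, and similarly $\xi'_{\le e}$, which is a function of $u_{\le e}$. The whole family $\xi'$ is a function of $\xi'_{\le e}$ and of $(u_t)_{t\not\subseteq e}$, and the latter is independent of $u_{\le e}$. Therefore
\begin{equation}\label{descend}
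\P(G|\xi')=\P(G|\xi'_{\le e})\qquad\text{for all } G\in\sigma(u_{\le e}).
\end{equation}

Let $E'_e\in\sigma(\xi'_e)$ correspond to $E_e$. Approximate it to within $\delta/L$ by a finite union $E''_e$ of dyadic boxes in the variables $u_{\le e}$, using a common mesh. We are now in a finite product space, with $\P(\bigwedge_eE''_e)\le2\delta$. Let $G_\emptyset$ be the union of those mesh intervals for $u_\emptyset$ which lie in $E''_\emptyset$ and on which $\bigwedge_eE''_e$ has conditional probability at most $2\delta/\eps'$. Then $\P(E''_\emptyset\setminus G_\emptyset)\le\eps'$.

The sets $\{t:\emptyset\ne t\subseteq e\}$, for $e\in\ideal$, form a family closed under intersection, in which they have height $|e|$. If $C$ is large, we can therefore apply Theorem \ref{product}, with parameter $\eps'$, over each interval in $G_\emptyset$. Over the other intervals we take the full event for each $e\ne\emptyset$. This produces $G_e\in\sigma(u_{\le e})$ with $\bigwedge_{e\in\ideal}G_e=\emptyset$ and $\P(E'_e\setminus G_e)\le2\eps'$.

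Put $H_e:=\{\P(G_e|\xi'_{\le e})>1-1/L\}$. Then $\P(E'_e\setminus H_e)\le L\,\P(E'_e\setminus G_e)\le\eps/2$. By \eqref{descend} and the union bound, $\P(\bigwedge_eG_e|\xi')>0$ almost everywhere on $\bigwedge_eH_e$, so $\bigwedge_eH_e$ is null. Each $H_e$ is a Borel condition on $\xi'_{\le e}$, and the same condition on $\xi_{\le e}$ defines an event in $\B_e$. These events have null intersection. Applying \cite[Theorem 4.2]{tao} to them, with parameter $\eps/2$, completes the proof.
\end{proof}

\section{Three-dimensional corners}\label{corner-sec}

When $d=3$, each link of the chain in Theorem \ref{product} costs a tower, because a family of graphs has to be regularised. For corners we shall instead regularise these graphs on separate boxes, at exponential cost, in the manner of Duke, Lefmann and R\"odl \cite{dlr}. Lemma \ref{chain} will still be usable provided that the sides of each box are Gowers uniform. The device of making the sides uniform comes from Shkredov's work \cite{shkredov}, and was used in three dimensions over finite fields by Lacey and McClain \cite{lm}.

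Let $V:=\{0,1,2,3\}$, and let $\cL$ be the family of its $L=15$ proper subsets. Those of size three are called \emph{faces}. We give each $x\in\Z^3$ the additional coordinate $x_0:=x_1+x_2+x_3$, so that the coordinates in any face determine $x$. We write $\mu_U$ for the uniform measure on a finite set $U$. Implied constants in this section are absolute, and $J$ is a large integer to be chosen at the end.

For a real function $f$ on a finite arithmetic progression $X$, extended by zero, we write $\|f\|_{U^3(X)}^8$ for the sum
$$\sum_{y\in\Z,\,h\in\Z^3}\ \prod_{\omega\in\{0,1\}^3}f(y+\omega\cdot h),$$
divided by the same sum for the indicator of $X$. We use the following theorem of Gowers \cite{gowers-sz}, in the form stated in \cite[\S2]{prendiville}.

\begin{theorem}[Local inverse theorem]\label{inverse}
There is an absolute constant $C$ with the following property. Let $0<\gamma\le1/2$ and $\beta:=\gamma^C$. If $f:X\to[-1,1]$ has $\|f\|_{U^3(X)}\ge\gamma$, then $X$ can be partitioned into progressions $P$, of average length at least $\beta|X|^\beta$, with $\sum_P|\sum_{y\in P}f(y)|\ge\beta|X|$.
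\end{theorem}

\begin{definition}[Cells]
A \emph{grid} of side $\ell$ is a set $\Gamma=z+r\{0,\dots,\ell-1\}^3$, where $z\in\Z^3$ and $r\ge1$. On $\Gamma$ the coordinate $x_v$ ranges over a progression $X_v$ with $\ell\le|X_v|\le3\ell$. A \emph{cell} is specified by a grid and sets $Y_v\subseteq X_v$ for $v\in V$. We identify it with the set
$$U:=\{x\in\Gamma:x_v\in Y_v\text{ for all }v\in V\}.$$
Put $\sigma_v:=\mu_\Gamma(x_v\in Y_v)$. The cell is \emph{$K$-dense} if $|U|\ge\ell^3/K$, and \emph{uniform} if $\|\I(Y_v)-\sigma_v\|_{U^3(X_v)}\le J^{-10}$ for all $v$. Let $\P_U$ be the uniform measure on $\prod_{v\in V}Y_v$, a set which contains $U$. Systems and good points \emph{on $U$} refer to this product space.
\end{definition}

A $K$-dense cell has $\sigma_v\ge1/K$ and $|Y_v|\ge\ell/K$. We shall repeatedly partition most of a set into cells, and call the other points \emph{discarded}. Discarded points are treated as singleton atoms, so that successive partitions refine one another.

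\begin{lemma}[Subdivision]\label{subdivide}
There is an absolute constant $C_0\ge1$ with the following property. Let $K,R,1/\theta\in[1,J]$. Let $U$ be a $K$-dense cell of side $\ell$, with $\ln\ln\ell\ge2J^{C_0}$, carrying a $1$-system of size at most $R$. Then all but $\theta|U|$ points of $U$ can be partitioned into uniform $(2KR/\theta)$-dense cells, whose sides $\ell'$ obey $\ln\ln\ell'\ge\ln\ln\ell-J^{C_0}$, and each of whose product spaces lies in one atom of the system.
\end{lemma}

It is important here that the density of the new cells does not depend on $J$.

\begin{proof}
We first describe a single step. Take a grid, rescaled to $\Gamma=\{0,\dots,\ell-1\}^3$, with $\ln\ln\ell\ge J$. Suppose that $Y\subseteq X_v$, and that $f:=\I(Y)-\mu_\Gamma(x_v\in Y)$ has $U^3(X_v)$ norm greater than $J^{-10}$. Apply Theorem \ref{inverse} with $\gamma=J^{-10}$.

The progressions shorter than $\ell^{\beta/2}$ cover $O(\ell^{1-\beta/2}/\beta)$ points of $X_v$. Every other progression $P$ has difference $r=O(\ell^{1-\beta/2})$. For each such $P$, partition $\Z^3$ into grids of difference $r$ and side $\ell':=\lfloor\ell^{\beta/4}\rfloor$, and keep those contained in $\Gamma\cap\{x_v\in P\}$. A point with $x_v\in P$ is lost only if it is within $r\ell'$ of the boundary of $\Gamma$, or $x_v$ is among the first or last $3\ell'$ terms of $P$. We have thus partitioned all but a proportion $O(\ell^{-\beta/4}/\beta)$ of $\Gamma$ into grids of diameter $O(\ell^{1-\beta/4})$. Let $\cG$ be the resulting factor.

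Choose $g:X_v\to\{\pm1\}$, constant on each progression, with $\sum fg\ge\beta\ell$. The weight $\rho(y):=\ell\mu_\Gamma(x_v=y)$ is $O(1/\ell)$-Lipschitz. For $0<\tau<1$ it is less than $\tau$ at only $O(\sqrt\tau\,\ell)$ points of $X_v$. (It equals $1$ unless $v=0$, when it is a normalised threefold convolution of an interval.) Let $\tau$ be a small constant multiple of $\beta^2$, and put $\psi:=g/\max(\rho,\tau)$. Then
$$\E_{\mu_\Gamma}\big(f(x_v)\psi(x_v)\big)\ge\beta/2.$$
Moreover $|\psi|\le1/\tau$, and $\psi(x_v)$ varies by $O(\tau^{-2}\ell^{-\beta/4})$ on each atom of $\cG$. Hence $\|\E_{\mu_\Gamma}(f(x_v)|\cG)\|_{L^1}\ge\beta\tau/4$. As $f(x_v)$ has mean zero, passing to $\cG$ increases the mean square of the conditional probability of $\{x_v\in Y\}$ by at least $J^{-O(1)}$.

Now consider the at most $4R$ sets $Y$ into which the given system divides the $Y_v$. Starting from the grid of $U$, perform the above step in every current grid on which one of these sets fails to be uniform, and repeat. While such grids have total measure at least $\theta/4K$, the sum of the mean squares increases by at least $J^{-O(1)}$. This sum is at most $4R$, so we stop after $J^{O(1)}$ rounds. Each round lowers $\ln\ln\ell$ by $O(\ln J)$. If $C_0$ is large, the sides therefore obey the stated bound, and the points lost have total measure less than $\theta/4K$.

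Discard the remaining non-uniform grids. In each other grid, $U$ splits into at most $R$ uniform cells. Discard those which are not $(2KR/\theta)$-dense. In total we have discarded at most $\theta\ell^3/K\le\theta|U|$ points.
\end{proof}

Given a cell and an integer $Q\le J$, cut each $X_v$ into $Q$ consecutive pieces of nearly equal length. We write $\cI_Q$ for the resulting $1$-system on the cell.

\begin{lemma}[Comparison of measures]\label{compare}
Let $U$ be a uniform $J$-dense cell of side $\ell\ge J^{10}$. Then each of the $Q$ pieces of $Y_v$ has $\P_U$-measure between $1/2Q$ and $2/Q$. Let $\cQ$ be a $1$- or $2$-system refining $\cI_Q$, let $s\in\cL$, and let $\phi$ be a $[0,1]$-valued $\B_s$-measurable function. If $s$ is a face, assume also that $\phi$ is $\cQ'[s]$-measurable for some $2$-system $\cQ'$ of size at most $J$ refining $\cQ$. Then
$$\big\|\E_{\mu_U}(\phi|\cQ[s])-\E_{\P_U}(\phi|\cQ[s])\big\|_{L^1(\mu_U)}=O(1/Q).$$
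\end{lemma}

\begin{proof}
Rescale the grid to have difference $1$, and embed the $X_v$ in a cyclic group of order $100\ell$. There the functions $f_v:=\I(Y_v)-\sigma_v\I(X_v)$ have $U^3$ norm $O(J^{-10})$, and hence $U^2$ norm $O(J^{-10})$. The Fourier coefficients of an interval $I$ are bounded in $\ell^{4/3}$, so $|Y_v\cap I|=\sigma_v|I|+O(J^{-10}\ell)$ for $I\subseteq X_v$. Since $\sigma_v\ge1/J$, the first claim follows.

Choose a face $e=V\setminus\{w\}$ containing $s$, and regard $x_w$ as a linear function of $x_e=(x_v)_{v\in e}$. Three applications of Cauchy--Schwarz give the standard estimate
$$\sum_{x_e\in\prod_{v\in e}Y_v}f_w(x_w)\Phi(x_e)=O(J^{-10}\ell^3)$$
whenever $\Phi$ is a product of $[-1,1]$-valued functions of at most two variables. Let $\psi$ be a $[-1,1]$-valued function with the measurability assumed of $\phi$. It is a sum of at most $J$ such products. Dividing by $|U|\ge\ell^3/J$, we obtain
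$$\E_{\mu_U}\psi=\lambda\,\E_{\P_U}(\psi\I(S))+O(J^{-8}),$$
where $S:=\{x_e:x_w\in X_w\}$ and $\lambda:=\sigma_w\prod_{v\in e}|Y_v|/|U|$.

The set $S$ is a slab occupying at least a third of $\prod_{v\in e}X_v$. Its boundary meets $O(Q^2)$ of the $Q^3$ products of pieces. By the first claim, $S$ therefore differs from an event $S'\in\cI_Q[e]$ by a set of $\P_U$-measure $O(1/Q)$. The same reasoning with a large constant in place of $Q$ shows that $\P_U(S)$ is bounded below. Taking $\psi=1$ then gives $\lambda=O(1)$. Thus
$$\E_{\mu_U}\psi=\E_{\P_U}(\psi\zeta)+O(1/Q),\qquad \zeta:=\lambda\P_U(S'|\B_s),$$
and $\zeta$ is $\cI_Q[s]$-measurable because the coordinates are independent.

Finally take $\psi:=(\phi-\E_{\P_U}(\phi|\cQ[s]))g$, where $g$ is any $\cQ[s]$-measurable sign. Then $\E_{\P_U}(\psi\zeta)=0$, and maximising over $g$ gives the result.
\end{proof}

The next proposition replaces the case $j=2$ of Proposition \ref{reg}. Every cell from now on will arise from $[n]^3$ by at most $J$ successive applications of Lemma \ref{subdivide}. We assume that
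\begin{equation}\label{nlarge}
\ln\ln n\ge(J+2)J^{C_0},
\end{equation}
so that the conditions on sides always hold.

\begin{proposition}[Local regularity lemma]\label{local}
There is an absolute integer constant $C_1$ with the following property. Let $M\ge C_1$ be an integer with $2^{M^{C_1}}\le J$, and let $U$ be an $M$-dense cell with a $2$-system $\cP$ of size at most $M$. Then at most $M^{C_1}$ successive subdivisions produce disjoint uniform $2^{M^{C_1}}$-dense cells in $U$, each with a $2$-system $\cQ$ of size at most $M^{C_1}$, such that:
\begin{itemize}
\item[(i)] $\cQ$ refines both the restriction of $\cP$ and $\cI_Q$, for some $M\le Q\le M^{C_1}$;
\item[(ii)] all but $|U|/M$ points of $U$ lie in one of these cells and are $(1/M,M^{C_1})$-good for its system.
\end{itemize}
\end{proposition}

\begin{proof}
Put $a:=1/(50M^2)$, $\theta:=a^{15}/(240M)$, $Q:=\theta^{-3}$ and $N:=(2Q)^4$. The factors $\cP_s$ with $|s|=2$ have $q\le6M$ atoms $C$ in total. By independence and Lemma \ref{compare}, every point of a uniform $J$-dense cell is $(0,N)$-good for $\cI:=\cI_Q$.

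We construct families of cells $\cU_0,\cU_1,\dots$, always using Lemma \ref{subdivide} with loss $\theta^7$. To get $\cU_0$, subdivide $U$ according to the factors of $\cP$ of height $1$. In each cell of $\cU_i$, apply Lemma \ref{weak} to $\cI$ and the $q$ atoms, with $\gamma=\theta/N$. This gives a $1$-system $\cI'$ of size $2^{M^{O(1)}}$. Subdivide according to $\cI'$ to get $\cU_{i+1}$. For $i\le q/\theta^4$, the cells of $\cU_i$ are $2^{M^{O(1)}}$-dense, and at most $\theta|U|$ points have been discarded.

For a pair $s$, let $\cG_{i,s}$ be the factor of $U$ generated by the cells of $\cU_i$ and their factors $\cI[s]$. Define $\cG'_{i,s}$ in the same way from $\cI'[s]$. Then $\cG_{i,s}\subseteq\cG'_{i,s}\subseteq\cG_{i+1,s}$. By Pythagoras' theorem, there is an $i\le q/\theta^4$ such that
$$\big\|\mu_U(C|\cG'_{i,s})-\mu_U(C|\cG_{i,s})\big\|_{L^2(\mu_U)}\le\theta^2$$
for every pair $s$ and every atom $C$ of $\cP_s$.

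On each $U'\in\cU_i$ put $b_C:=\P_{U'}(C|\cI'[s])-\P_{U'}(C|\cI[s])$. Integrals below are over the union of these cells. Two applications of Lemma \ref{compare} give $\int|b_C|\,d\mu_U\le\theta^2+O(1/Q)$. A third, with $\phi=|b_C|$, gives
$$\int\E_{\P_{U'}}\big(|b_C|\,\big|\,\cI[s]\big)\,d\mu_U\le2\theta^2.$$
The same lemma shows that the points of $C$ with $\P_{U'}(C|\cI[s])<a$ have $\mu_U$-measure at most $a+O(1/Q)\le2a$. Hence the points which are discarded, or which violate \eqref{typical} in their cell, have measure at most $\theta+q(2\theta+2a)\le1/M$.

On each cell of $\cU_i$, let $\cQ$ consist of $\cI$ and the restrictions of the $\cP_s$ with $|s|=2$. Its size is at most $MQ^4$. It satisfies (i), since the factors of $\cP$ of height $1$ are trivial on the cell. By Lemma \ref{count}, the remaining points are $(1/M,2N/a^{15})$-good, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{corners}]
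Let $C_2$ be a large absolute constant, and put
$$T:=\lceil8\ln(10/\alpha)\rceil,\quad M_0:=\lceil C_2/\alpha\rceil,\quad N_i:=2^{M_i^{C_1}},\quad M_{i+1}:=2^{N_i^{22}},\quad J:=M_T.$$
Then $J\le\Ack_2(O(T))$, so \eqref{nlarge} holds if the constant in the theorem is large. The number of successive subdivisions below is at most $\sum_{i<T}M_i^{C_1}\le J$.

Suppose that $A$ contains no corner. For a face $e$, let $E_e$ be the set of $y\in\Z^V$ which agree on $e$ with some point of $A$. If $y$ lies in all four $E_e$, then the four corresponding points of $A$ form a corner with $r=y_0-y_1-y_2-y_3$, so $r=0$. For every cell $U$ it follows that
\begin{equation}\label{diag}
\P_U\Big(\bigwedge_eE_e\Big)\le1/|Y_0|.
\end{equation}

Start with the cell $[n]^3$ and the trivial system. At stage $i=0,\dots,T-1$, apply Proposition \ref{local} with parameter $M_i$ to each current cell and its system. This yields $N_i$-dense cells $U$ with systems $\cQ_i$. In each of them apply Lemma \ref{weak} to the four $E_e$, with $\gamma=N_i^{-10}$. The resulting system $\cQ_i'$ has size at most $M_{i+1}$, and is passed to the next stage. Put
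$$D_{i,e}:=\{\P_U(E_e|\cQ_i'[e])>N_i^{-2}\}.$$
Since $|Y_0|\ge\ell/N_i\ge N_i^{10}$, the argument for \eqref{few}, together with \eqref{diag}, gives
\begin{equation}\label{few2}
\P_U\Big(\bigwedge_eD_{i,e}\Big)\le N_i^8\cdot5N_i^{-10}<\frac1{4N_i}.
\end{equation}
A point of $U$ is determined by its coordinates in $e$. Therefore
\begin{equation}\label{cover}
|(A\cap U)\setminus D_{i,e}|\le N_i^{-2}\prod_{v\in e}|Y_v|\le3|U|/N_i.
\end{equation}

We now use the measure $\mu:=\mu_{[n]^3}$. Regard $D_{i,e}$ as a subset of $[n]^3$, by taking the union of its intersections with the cells of stage $i$. Let $\cG_{i,e}$ be the factor generated by these cells and their factors $\cQ_i[e]$. These factors increase with $i$, and $D_{i,e}\in\cG_{i+1,e}$ for $i<T-1$. Put $p_{i,e}:=\mu(D_{i,e}|\cG_{i,e})$. We claim that some $x\in A$ has the following properties, for all $i<T$ and all faces $e$:
\begin{itemize}
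\item[(a)] $x$ lies in a cell $U$ of stage $i$, and is $(1/M_i,N_i)$-good for $\cQ_i$;
\item[(b)] $x\in D_{i,e}$;
\item[(c)] $|p_{i,e}(x)-\P_U(D_{i,e}|\cQ_i[e](x))|\le1/100$;
\item[(d)] $\prod_{j<T}p_{j,e}(x)\ge\alpha/10$.
\end{itemize}
Indeed, by Proposition \ref{local}, \eqref{cover} and Lemma \ref{compare}, the first three properties exclude a subset of $A$ of measure $O(\sum_i1/M_i)=O(\alpha/C_2)$. By Lemma \ref{chain}, the fourth excludes a further set of measure at most $4\alpha/10$. This proves the claim.

By (d), some $i$ satisfies
$$\sum_e(1-p_{i,e}(x))\le\sum_e\ln\frac1{p_{i,e}(x)}\le\frac{4\ln(10/\alpha)}T\le\frac12.$$
By (a), (c) and the union bound, the $\P_U$-probability of $\bigwedge_eD_{i,e}$ given the atom $\cQ_i[V](x)$ is at least $\frac12-\frac4{100}-\frac4{M_i}\ge\frac14$. This atom has $\P_U$-measure at least $1/N_i$, contradicting \eqref{few2}.
\end{proof}

\begin{remark}\label{patterns}
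One can arrange $r>0$ by applying the theorem to $A\cap(z-A)$, which has density at least $\alpha^2/8$ for some $z$. Now let $S=\{0,s_1,s_2,s_3\}\subset\Z^t$, and let $A\subseteq[n]^t$ have density $\alpha$. If $n\ge C_Sn'/\alpha$, then averaging over $z$ shows that one of the sets $\{u\in[n']^3:z+\sum_iu_is_i\in A\}$ has density at least $\alpha/2$. A corner in this set gives a homothetic copy of $S$ in $A$. Thus a tower of height $O_S(\log(1/\alpha))$ suffices for every four-point pattern.
\end{remark}

\appendix

\section{Iteration in the Ackermann hierarchy}

Let $\log^*x$ be the least positive integer $u$ with $\Ack_2(u)\ge x$. The values $\Ack_j(x)$ are non-decreasing in both $j$ and $x$, and $\Ack_j(x+1)\ge2^{\Ack_j(x)}$ for $j\ge2$.

\begin{lemma}\label{ack}
Let $j\ge1$ and $c\ge2$ be integers. Put $R(M):=M^c$ if $j=1$, and $R(M):=\Ack_j(M^c)$ otherwise. If $M_0\ge2$ is an integer and $M_{i+1}=2^{R(M_i)^6}$, then
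$$M_t\le\Ack_{j+1}\big(t+\log^*M_0+O_c(1)\big).$$
\end{lemma}

\begin{proof}
If $j=1$, put $y_i:=12cM_i^{6c}$. Then $y_{i+1}=12c\,2^{y_i/2}\le2^{y_i}$.

If $j\ge2$, choose $b=b(c)$ so that the $b$-fold iterate of $z\mapsto2^z$ is at least $2^{cz^6}+b$ for all $z\ge2$. Put $y_i:=M_i^c+b$. With $z=\Ack_j(M_i^c)$, we have
$$y_{i+1}=2^{cz^6}+b\le\Ack_j(M_i^c+b).$$

In both cases $y_{i+1}\le\Ack_j(y_i)$, and $y_0\le\Ack_{j+1}(u)$ for some $u=\log^*M_0+O_c(1)$. Hence $M_t\le y_t\le\Ack_{j+1}(u+t)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{dlr} R. Duke, H. Lefmann, V. R\"odl, \emph{A fast approximation algorithm for computing the frequencies of subgraphs in a given graph}, SIAM J. Comput. \textbf{24} (1995).

\bibitem{fox} J. Fox, \emph{A new proof of the graph removal lemma}, Ann. of Math. \textbf{174} (2011).

\bibitem{fk} A. Frieze, R. Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica \textbf{19} (1999).

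\bibitem{gowers-sz} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem{gowers-hyper} W. T. Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. \textbf{166} (2007).

\bibitem{jllos} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni, M. Sawhney, \emph{Quasipolynomial bounds for the corners theorem}, arXiv:2504.07006.

\bibitem{lm} M. Lacey, W. McClain, \emph{Three dimensional corners: a box norm proof}, preprint (2008).

\bibitem{lim} Z. L. Lim, \emph{A short proof of Szemer\'edi's theorem via communication complexity}, arXiv:2612.44363.

\bibitem{ms-sparse} G. Moshkovitz, A. Shapira, \emph{A sparse regular approximation lemma}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem{ms} G. Moshkovitz, A. Shapira, \emph{A tight bound for hypergraph regularity}, Geom. Funct. Anal. \textbf{29} (2019); arXiv:1907.07639.

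\bibitem{nrs} B. Nagle, V. R\"odl, M. Schacht, \emph{The counting lemma for regular $k$-uniform hypergraphs}, Random Structures Algorithms \textbf{28} (2006).

\bibitem{peluse} S. Peluse, \emph{Finite field models in arithmetic combinatorics -- twenty years on}, arXiv:2312.08100.

\bibitem{prendiville} S. Prendiville, \emph{Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case}, Discrete Anal. 2017, Paper No. 5.

\bibitem{rs} V. R\"odl, J. Skokan, \emph{Regularity lemma for $k$-uniform hypergraphs}, Random Structures Algorithms \textbf{25} (2004).

\bibitem{rsz} I. Ruzsa, E. Szemer\'edi, \emph{Triple systems with no six points carrying three triangles}, Colloq. Math. Soc. J. Bolyai \textbf{18} (1978).

\bibitem{shelah} S. Shelah, \emph{HJ numbers revisited}, arXiv:2607.14732.

\bibitem{shkredov} I. D. Shkredov, \emph{On a generalization of Szemer\'edi's theorem}, Proc. London Math. Soc. \textbf{93} (2006).

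\bibitem{soly} J. Solymosi, \emph{A note on a question of Erd\H{o}s and Graham}, Combin. Probab. Comput. \textbf{13} (2004).

\bibitem{tao-hyper} T. Tao, \emph{A variant of the hypergraph removal lemma}, J. Combin. Theory Ser. A \textbf{113} (2006).

\bibitem{tao} T. Tao, \emph{A correspondence principle between (hyper)graph theory and probability theory, and the (hyper)graph removal lemma}, J. Anal. Math. \textbf{103} (2007); arXiv:math/0602037.

\end{thebibliography}

\end{document}
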